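\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Neumann--Moser system on a Hilbert sphere]{The Neumann--Moser system on a Hilbert sphere\\ and the Korteweg--de Vries hierarchy}
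\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the correspondence between the C.~Neumann system and the Korteweg--de Vries hierarchy from finitely many distinct eigenvalues to an arbitrary semibounded self-adjoint operator, and we determine its range.

A Schr\"odinger potential comes from a Neumann system of finite energy if and only if its operator is bounded below and its reflection coefficient is integrable at high energies. We list all Neumann systems that produce a given potential.

We construct the higher Mumford flows on the phase space and find the exact integer order of regularity that each of them requires. It follows that the $k$-th Korteweg--de Vries equation has a global, uniformly bounded solution whenever the reflection coefficient has a finite moment of order $k-1$. These solutions are limits of solutions in hyperelliptic Kleinian functions.
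\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A particle on the unit sphere with potential energy $\frac12\ip{Ax}{x}$ moves according to
\[
-\ddot x+q(t)\,x=Ax,\qquad \|x\|=1,
\]
where $q$ is a Lagrange multiplier. C.~Neumann \cite{Neu} integrated this system on the two-dimensional sphere. Integrals in every finite dimension were found by Uhlenbeck \cite{Uhl} and Devaney \cite{Dev}. In an eigenbasis of $A$, each coordinate of $x$ solves a Schr\"odinger equation with the same potential $q$. By the work of Moser and Trubowitz (see \cite{Mos}) and of Veselov \cite{Ves}, this observation identifies the Neumann systems with the finite-gap potentials. Mumford \cite{Mum} described the identification by means of three polynomials, and Buchstaber \cite{Buc} treated the resulting Mumford system in hyperelliptic Kleinian functions.

Our starting point is the paper of Baron \cite{Bar}, in which $A$ is a matrix with distinct eigenvalues. Baron inverts the Moser transformation, which sends $(x,\dot x)$ to the three polynomials, and relates the integrals on the two sides. Baron then shows that every solution extends to a solution of the Mumford system and solves a stationary Korteweg--de Vries (KdV) hierarchy. Matrices with multiple eigenvalues were studied by Dullin and Han{\ss}mann \cite{DH}.

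Infinite-dimensional examples are also classical. McKean and Trubowitz \cite{MT} wrote the constant $1$ as a series of squared eigenfunctions of a smooth periodic potential. Deift, Lund, and Trubowitz \cite{DLT} represented KdV and other equations as constrained motions of infinitely many oscillators. These works start from a class of potentials with a developed spectral theory. We know of no earlier description of all the potentials that Neumann systems produce.

The description involves the generalized reflection coefficient $R_q(\la)$, which is defined through the Weyl functions and requires no decay of $q$. Kotani \cite[Theorems 2 and 3]{Kot} constructed classical solutions of the $k$-th KdV equation under the condition
\begin{equation}\tag{$*_r$}\label{star}
-\partial^2+q\ \text{ is bounded below},\qquad \int_1^\infty \la^r|R_q(\la)|\,d\la<\infty
\end{equation}
with $r=3k+1$. Reflectionless data were treated by Binder, Damanik, Goldstein, and Luki\'c \cite{BDGL} and by Luki\'c and Young \cite{LY} under Craig-type conditions on the gaps. Eichinger, VandenBoom, and Yuditskii \cite{EVY} assumed instead a Widom spectrum with the Direct Cauchy Theorem and a moment condition. These three papers also prove almost periodicity. Chapouto, Killip, and Vi\c san \cite{CKV} showed that bounded solutions of KdV are unique. More recently, flows without a lower spectral bound were constructed in \cite{KKZ}, and global solutions of KdV for all data in $W^{72,\infty}$ were constructed in \cite{GWP}.

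\vspace{.25cm}
In the present paper, $A$ is any self-adjoint operator that is bounded below on a real Hilbert space. Its spectrum may be unbounded, continuous, and of any multiplicity. Positivity is essential to our arguments, so we do not consider the complexified system. We denote by $\cM^r$ the set of states for which $|A|^{(r+1)/2}x$ and $|A|^{r/2}\dot x$ have finite norm, so that $\cM^0$ is the space of finite energy. There are five main results.

\begin{mainthm}[See Lemma \ref{eta-lem}, Theorem \ref{class-th}, and Corollary \ref{orbit-cor}]
Every solution of finite energy has a conserved function $\eta\colon\R\to[0,2]$, which replaces the spectral curve. The solution lies in $\cM^r$ if and only if $\int_1^\infty\la^r\eta\,d\la<\infty$, and it is then bounded in $\cM^r$ uniformly in time.
\end{mainthm}

\begin{mainthm}[See Theorem \ref{main-th}]
The map $(A,x,\dot x)\mapsto(q,\eta)$ is a bijection from minimal Neumann systems with a chosen state, taken up to orthogonal equivalence, onto the pairs such that $-\partial^2+q$ is bounded below, $\eta=1$ near $-\infty$, $\eta$ is integrable near $+\infty$, and
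\[
|R_q(\la)|\le\sin\frac{\pi\eta(\la)}{2}\quad\text{for almost every }\la .
\]
Its inverse is given by an explicit formula.
\end{mainthm}

\begin{mainthm}[See Corollary \ref{char-cor}]
A real locally integrable function $q$ is the potential of a Neumann solution in $\cM^r$ if and only if \eqref{star} holds. Bounded operators $A$ give exactly the semibounded potentials that are reflectionless on a right half-line.
\end{mainthm}

\begin{mainthm}[See Theorems \ref{flow-th} and \ref{sharp-th}]
The Neumann flow and the next $r+1$ Mumford flows define a continuous action of $\R^{r+2}$ on $\cM^r$. If $A$ is unbounded, the following flow has no continuous extension to $\cM^r$.
\end{mainthm}

\begin{mainthm}[See Theorem \ref{kdv-th}, Corollary \ref{kdv-cor}, and Theorem \ref{klein-th}]
Under \eqref{star}, the first $r+1$ KdV equations have a joint global, uniformly bounded, distributional solution with initial value $q$. It is a locally uniform limit of solutions in hyperelliptic Kleinian functions.
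\end{mainthm}

Thus the moment $3k+1$ of \cite{Kot} is lowered to $k-1$, and to $k+1$ for classical solutions. For the KdV equation itself and reflectionless data, a finite total length of the gaps is enough.

Several ingredients are borrowed. Exponential Herglotz representations underlie the trace formula of Gesztesy and Simon \cite{GS}. Uniform estimates of a potential by its reflection coefficient, and the invariance of $|R_q|$ under KdV, are due to Kotani and Li \cite{KL} and Kotani \cite{Kot}. We do not claim such a priori statements as new. The control of high frequencies by a generating function of integrals follows Killip and Vi\c san \cite{KV}. See \cite{BHMP,CaKV} for related work on the Kirchhoff--Pohozaev equation. Lemma \ref{bounded-lem} is a standard loop algebra computation (compare \cite{FNR}), and Lemma \ref{rigid-lem} is modeled on Bennewitz's proof \cite{Ben} of the Borg--Marchenko theorem.

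\vspace{.25cm}
\noindent Here is the plan of the text.\\
Section \ref{s1} sets up the Neumann system in a Hilbert space.\\
Section \ref{s2} defines and inverts the Moser transformation.\\
Section \ref{s3} studies the integrals and the norms that they control.\\
Section \ref{s4} classifies Neumann systems in terms of their potentials.\\
Section \ref{s5} constructs the Mumford flows.\\
Section \ref{s6} applies these flows to the KdV hierarchy.\\
Appendix \ref{sA} states the classical facts that we use, labeled (A1)--(A4).

\section{The Neumann system on a Hilbert sphere}\label{s1}

Let $\cH$ be a real Hilbert space of any dimension, and let $A$ be a self-adjoint operator on $\cH$ that is bounded below. We extend the inner product bilinearly to the complexification. Let $\cH^s$ be the domain of $(1+|A|)^{s/2}$, and let $P_s$ be the spectral projection of $A$ on $(-\infty,s]$. Expressions such as $\ip{Ax}{x}$ are understood as quadratic forms. For an integer $r\ge0$, put
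\[
\cM^r=\big\{(x,y)\in\cH^{r+1}\times\cH^r:\ \|x\|=1,\ \ip{x}{y}=0\big\}.
\]

\begin{definition}
The \emph{Neumann system} on $\cM^0$ is
\begin{equation}\label{N-sys}
\dot x=y,\qquad \dot y=(q-A)x,\qquad q=\ip{Ax}{x}-\|y\|^2 .
\end{equation}
A \emph{triple} is a collection $(A,x,y)$ with $(x,y)\in\cM^0$. Its \emph{potential} is the function $q(t)$ along the solution that starts at $(x,y)$, and its \emph{energy} is $h_0=\ip{Ax}{x}+\|y\|^2$.

A triple is of \emph{class $r$} if $(x,y)\in\cM^r$. It is \emph{bounded} if $x$ and $y$ lie in the range of some $P_s$. It is \emph{minimal} if the vectors $f(A)x$ and $f(A)y$, for bounded Borel functions $f$, span a dense subspace. Two triples are \emph{equivalent} if an orthogonal isomorphism carries one to the other.
\end{definition}

Replacing $A$ by $A+a$ adds the constant $a$ to $q$ and to $h_0$ and does not change the trajectories. We may therefore assume that $A\ge0$ whenever this is convenient.

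\begin{lemma}\label{wp-lem}
System \eqref{N-sys} defines a continuous global flow on $\cM^0$ that preserves $h_0$. On the range of every $P_s$,
\begin{equation}\label{transfer}
\binom{x(t)}{y(t)}=T(A;t)\binom{x(0)}{y(0)},\quad\text{where}\quad
\dot T(z;t)=\begin{pmatrix}0&1\\ q-z&0\end{pmatrix}T(z;t),\quad T(z;0)=I .
\end{equation}
\end{lemma}

\begin{proof}
The system $\dot x=y$, $\dot y=-Ax$ generates a strongly continuous group on $\cH^1\times\cH$, and the map $(x,y)\mapsto(0,qx)$ is Lipschitz on bounded sets. Hence there is a unique local mild solution, which depends continuously on the data and exists as long as it is bounded. The pair $(P_sx,P_sy)$ solves a linear equation with bounded coefficients, and this gives \eqref{transfer}.

Differentiate $\|P_sx\|^2$, $\ip{P_sx}{y}$, and $\ip{AP_sx}{x}+\|P_sy\|^2$, and let $s\to\infty$. For $\varphi=\|x\|^2-1$ we obtain $\dot\varphi=2\ip{x}{y}$, $\ddot\varphi=2q\varphi$, and $\dot h_0=q\dot\varphi$. So $\varphi\equiv0$ and $h_0$ is constant. Since $A$ is bounded below, the solution stays bounded.
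\end{proof}

By \eqref{transfer}, a solution never leaves the closed span of the vectors $f(A)x(0)$ and $f(A)y(0)$. Every triple therefore restricts to a minimal one with the same potential.

\section{The Moser transformation}\label{s2}

\begin{definition}
The \emph{measure} of a triple is the nonnegative real symmetric matrix measure $\mu=(\mu_{ij})$ whose entries $\mu_{11},\mu_{12},\mu_{22}$ are the spectral measures of $A$ for the pairs $(x,x)$, $(x,y)$, $(y,y)$. The \emph{Moser transform} of the triple is
\begin{equation}\label{N-def}
N(z)=\begin{pmatrix}U&V\\V&W\end{pmatrix}=\int\frac{d\mu(\la)}{\la-z}-\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\end{equation}
\end{definition}

The function $N$ is Herglotz, that is, $\Im N\ge0$ in the upper half-plane $\C_+$. Moreover, $\Im U>0$ there.

\begin{example}\label{fin-ex}
Let $A=\operatorname{diag}(a_1,\dots,a_{n+1})$ and $f(z)=\prod_j(z-a_j)$. Then $-fU$, $-\sqrt{-1}\,fV$, and $-fW$ are the three polynomials of \cite{Mum,Bar}.
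\end{example}

\begin{lemma}\label{inv-lem}
A minimal triple is determined by $N$ up to equivalence. A nonnegative real symmetric matrix measure $\mu$ is the measure of a minimal triple if and only if its support is bounded below and
\[
\mu_{11}(\R)=1,\qquad \int|\la|\,d\mu_{11}+\mu_{22}(\R)<\infty,\qquad \mu_{12}(\R)=0 .
\]
\end{lemma}

\begin{proof}
The function $N$ determines $\mu$ by (A1). For a minimal triple, the map $(f,g)\mapsto f(A)x+g(A)y$ extends to an orthogonal isomorphism $L^2(\mu;\R^2)\to\cH$. It takes multiplication by $\la$ to $A$ and the constant functions $(1,0)$ and $(0,1)$ to $x$ and $y$. The listed conditions say exactly that this model is a triple.
\end{proof}

\begin{lemma}\label{NM-lem}
Along a solution of \eqref{N-sys}, the Moser transform satisfies the \emph{Neumann--Moser system}
\begin{equation}\label{NM}
\dot U=2V,\qquad \dot V=W+(q-z)U,\qquad \dot W=2(q-z)V .
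\end{equation}
The function $H(z)=V^2-UW$ does not depend on $t$.
\end{lemma}

\begin{proof}
By \eqref{transfer}, on bounded sets of $\la$ we have
\begin{equation}\label{mu-eq}
\dot\mu_{11}=2\mu_{12},\qquad \dot\mu_{12}=\mu_{22}+(q-\la)\mu_{11},\qquad \dot\mu_{22}=2(q-\la)\mu_{12}.
\end{equation}
Integrate against $(\la-z)^{-1}$ and use $\mu_{11}(\R)=1$ and $\mu_{12}(\R)=0$. This gives \eqref{NM}, which implies $\dot H=0$.
\end{proof}

\section{Integrals}\label{s3}

In this section $A\ge0$. A \emph{ray} is a set $\{\arg z=\vartheta,\ |z|\ge1\}$ with $0<\vartheta<2\pi$. On a ray, $\la+|z|\le C|\la-z|$ for all $\la\ge0$. Square roots are always principal.

\subsection{Polynomial integrals}
Introduce the \emph{moments}
\[
u_j=\int\la^jd\mu_{11},\qquad v_j=\int\la^jd\mu_{12},\qquad w_j=\int\la^jd\mu_{22},
\]
and give them the \emph{weights} $2j$, $2j+1$, and $2j+2$. Thus $u_0=1$, $v_0=0$, and $q=u_1-w_0$. Put
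\[
\sigma=\la\mu_{11}+\mu_{22},\qquad \sigma_j=\int\la^jd\sigma,\qquad \Sigma_r=1+\sigma_0+\sigma_r,\qquad
\varepsilon_r(z)=\int\frac{\la^{r+1}d\sigma}{\la-z}.
\]
A triple is of class $r$ if and only if $\Sigma_r<\infty$. In that case all moments of weight at most $2r+2$ are bounded by $\Sigma_r$, and $\varepsilon_r(z)\to0$ along every ray.

\begin{lemma}\label{exp-lem}
For a triple of class $r$, on every ray,
\begin{equation}\label{H-exp}
-zH(z)=1+\sum_{j=0}^{r}h_jz^{-j-1}-z^{-r-1}\varepsilon_r(z)+O(|z|^{-r-2}),
\end{equation}
where
\[
h_j=u_{j+1}+\sum_{i=0}^{j}(u_iw_{j-i}-v_iv_{j-i}).
\]
The implied constant depends only on the ray, on $r$, and on an upper bound for $\Sigma_r$.
\end{lemma}

\begin{proof}
Put
\[
a=1+zU=\int\frac{\la\,d\mu_{11}}{\la-z},\qquad b=1+W=\int\frac{d\mu_{22}}{\la-z},\qquad c=zV=\int\frac{\la\,d\mu_{12}}{\la-z}.
\]
Then
\begin{equation}\label{abc}
-zH=1-(a+b)+ab-c^2/z .
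\end{equation}
The finite geometric expansion of $(\la-z)^{-1}$ gives
\begin{gather*}
a+b=-\sum_{j\le r}\sigma_jz^{-j-1}+z^{-r-1}\varepsilon_r,\qquad
c=-\sum_{j<r}v_{j+1}z^{-j-1}+O(|z|^{-r-1/2}),\\
a=-\sum_{j<r}u_{j+1}z^{-j-1}+O(|z|^{-r-1}),\qquad b=-\sum_{j<r}w_jz^{-j-1}+O(|z|^{-r-1}).
\end{gather*}
For $c$ we used the inequalities $2\sqrt\la\,|\mu_{12}|\le\sigma$ and $\sqrt\la/|\la-z|\le C|z|^{-1/2}$. Substitution into \eqref{abc} gives \eqref{H-exp}.
\end{proof}

In particular, $h_0,\dots,h_r$ are determined by $H$ and are conserved.

\subsection{The spectral shift}

\begin{lemma}\label{eta-lem}
On $\C\setminus\R$ the function $H$ takes no value in $(-\infty,0]$. Define the \emph{spectral shift} $\eta\colon\R\to[0,2]$ by $\arg H(\la+i0)=\pi(1-\eta(\la))$. Then $\eta=1$ on some half-line $(-\infty,\la_0)$, $\eta$ is integrable on $(\la_0,\infty)$, and
\begin{equation}\label{H-eta}
H(z)=\frac{1}{\la_0-z}\exp\Big(-\int_{\la_0}^\infty\frac{\eta(\la)\,d\la}{\la-z}\Big),\qquad
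h_0=\la_0+\int_{\la_0}^\infty\eta\,d\la .
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\C_+$ and $D=W-V^2/U$. For $\zeta=(-V/U,1)^\top$ we have $D=\bar\zeta^\top N\zeta$, so $\Im D\ge0$. Since $D\to-1$ along rays, either $\Im D>0$ or $D\equiv-1$. Thus $\arg U\in(0,\pi)$ and $\arg(-D)\in(-\pi,0]$. Hence $H=-UD$ has argument in $(-\pi,\pi)$. The lower half-plane follows by symmetry.

By \eqref{H-exp}, $H$ is analytic and positive on some $(-\infty,\la_0)$. The function $F=-\log(\la_0-z)-\log H$ has bounded imaginary part in $\C_+$. The boundary values of $\Im F$ are $0$ below $\la_0$ and $\pi\eta$ above $\la_0$. By (A2), $F$ is Herglotz, and its measure is $\eta\,d\la$ on $(\la_0,\infty)$. By \eqref{H-exp}, $F=(\la_0-h_0)/z+o(1/z)$ on the positive imaginary axis. Now (A1) gives \eqref{H-eta}.
\end{proof}

A shift of $A$ translates $H$ and $\eta$, so this lemma holds for every semibounded $A$. The same applies to part (a) below.

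\begin{theorem}\label{class-th}\leavevmode
\begin{enumerate}
\item[(a)] A triple is of class $r$ if and only if $\int_1^\infty\la^r\eta\,d\la<\infty$.
\item[(b)] Let two triples of class $r$ have the same $H$, and mark the quantities of the second one with a tilde. Then, for $s\ge1$,
\begin{equation}\label{tails}
\widetilde\Sigma_r\le C,\qquad \int_{(s,\infty)}\la^r\,d\tilde\sigma\le2\int_{(\sqrt s,\infty)}\la^r\,d\sigma+\frac{C}{\sqrt s},
\end{equation}
where $C$ depends only on $r$ and on an upper bound for $\Sigma_r$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Both conditions hold for $r=0$. Suppose that both hold for some $r$. Let $\nu$ be a finite positive measure on a right half-line with a finite $r$-th moment. As $s\to+\infty$, the integral $\int d\nu/(\la+s)$ is a polynomial in $1/s$ of degree at most $r+1$ plus the term
\[
(-s)^{-r-1}\int\frac{\la^{r+1}d\nu}{\la+s}=o(s^{-r-1}).
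\]
By monotone convergence, it is a polynomial in $1/s$ up to $O(s^{-r-2})$ if and only if the moment of order $r+1$ is finite.

By \eqref{H-exp}, this property holds for $\nu=\sigma$ if and only if $sH(-s)$ is a polynomial in $1/s$ up to $O(s^{-r-2})$. Since $sH(-s)\to1$, this is equivalent to the same property of $\log\big((\la_0+s)H(-s)\big)$. By \eqref{H-eta}, that is the property for $\nu=\eta\,d\la$ on $(\la_0,\infty)$. So the two conditions are equivalent for $r+1$, and (a) follows by induction.

(b) The triples have the same $h_0,\dots,h_r$. We have $h_0=\sigma_0$, and $h_j-\sigma_j$ is a polynomial in moments of weight at most $2j$. Induction on $j$ therefore bounds $\widetilde\Sigma_r$. Then \eqref{H-exp} gives $\tilde\varepsilon_r(-s)\le\varepsilon_r(-s)+C/s$. It remains to note that
\[
\int_{(s,\infty)}\la^rd\tilde\sigma\le2\tilde\varepsilon_r(-s),\qquad
\varepsilon_r(-s)\le\frac{\sigma_r}{\sqrt s}+\int_{(\sqrt s,\infty)}\la^rd\sigma .\qedhere
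\]
\end{proof}

\begin{corollary}\label{orbit-cor}
A solution that starts in $\cM^r$ is a bounded continuous curve in $\cM^r$. For $i\le2r$, the derivative $q^{(i)}$ is a universal polynomial in moments of weight at most $i+2$. In particular, it is bounded and continuous.
\end{corollary}

\begin{proof}
The first claim follows from Lemmas \ref{wp-lem} and \ref{NM-lem} and Theorem \ref{class-th}. For the second, \eqref{mu-eq} and \eqref{tails} give
\[
\dot u_j=2v_j,\qquad \dot v_j=w_j+qu_j-u_{j+1},\qquad \dot w_j=2qv_j-2v_{j+1}
\]
as long as all weights are at most $2r+2$. Each differentiation raises the weight by one.
\end{proof}

\section{From Neumann systems to Schr\"odinger operators and back}\label{s4}

\subsection{The Weyl matrix}
Call a real function $q\in L^1_{\mathrm{loc}}(\R)$ \emph{semibounded} if the quadratic form of $-\partial^2+q$ is bounded below on $C_c^\infty(\R)$. Let $\la_q$ be the bottom of the spectrum, and let $m_\pm$ be the Weyl functions at $t=0$, as in (A3). The \emph{Weyl matrix} and the \emph{reflection coefficient} are
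\[
M=\frac{-1}{m_++m_-}\begin{pmatrix}1&\frac12(m_+-m_-)\\[2pt] \frac12(m_+-m_-)&-m_+m_-\end{pmatrix},\qquad
R_q=\frac{m_++\overline{m_-}}{m_++m_-}.
\]
We have $\det M=-\frac14$. By (A1), the limit $R_q(\la)=R_q(\la+i0)$ exists almost everywhere, and $|R_q|=1$ almost everywhere off the spectrum. Put $\xi_\pm=(1,\pm m_\pm)^\top$. Then, for $\zeta\in\R^2$,
\begin{equation}\label{dets}
\zeta^\top M\zeta=\frac{(\zeta^\top\xi_+)(\zeta^\top\xi_-)}{\det(\xi_+,\xi_-)},\qquad
|R_q|=\frac{|\det(\xi_+,\bar\xi_-)|}{|\det(\xi_+,\xi_-)|}.
\end{equation}

\begin{lemma}\label{weyl-lem}
The potential of a triple satisfies
\begin{equation}\label{N=M}
m_\pm=\frac{\pm V-\sqrt H}{U},\qquad N=2\sqrt H\,M .
\end{equation}
If $A\ge0$, then on every non-real ray, for large $|z|$,
\begin{equation}\label{basic}
\frac1U=-z+O(1),\qquad \sqrt H=\frac{1+O(|z|^{-1})}{\sqrt{-z}},\qquad m_\pm=-\sqrt{-z}+O(|z|^{-1/2}),
\end{equation}
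uniformly over triples of bounded energy.
\end{lemma}

\begin{proof}
Assume that $A\ge0$, and put $\ell_\pm=(V\mp\sqrt H)/U$ along the solution. By \eqref{NM}, $\dot\ell_\pm+\ell_\pm^2=q-z$. In the proof of Lemma \ref{exp-lem} we saw that $a=O(|z|^{-1})$ and $c=O(|z|^{-1/2})$. This gives the first two estimates in \eqref{basic}, and also $V/U=O(|z|^{-1/2})$. Hence $\ell_\pm=\mp\sqrt{-z}+O(|z|^{-1/2})$ uniformly in $t$.

For large $z$ on the ray, $\exp\int_0^t\ell_\pm$ therefore solves the Schr\"odinger equation and decays exponentially at $\pm\infty$. So $m_\pm=\pm\ell_\pm(0)$ there, and on $\C\setminus\R$ by analyticity. Substitution into $M$ gives $N=2\sqrt H\,M$.
\end{proof}

To reverse this construction, we must decide for which $H$ the product $\sqrt H\,M$ is Herglotz. The next two lemmas answer this question.

\begin{lemma}\label{angle-lem}
Let $z\in\C_+$. The numbers $\zeta^\top M(z)\zeta$, for $\zeta\in\R^2\setminus\{0\}$, are nonzero. Their arguments fill the interval $[\frac\pi2-\alpha,\frac\pi2+\alpha]$, where $\alpha=\arcsin|R_q(z)|<\frac\pi2$.
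\end{lemma}

\begin{proof}
By \eqref{dets}, this set of numbers and $|R_q|$ do not change if we rescale $\xi_\pm$ or multiply both vectors by one matrix in $SL_2(\R)$. The group $SL_2(\R)$ moves the points $m_+$ and $-\overline{m_-}$ of $\C_+$ to $i\omega$ and $i/\omega$ for some $\omega\ge1$. We may thus assume that $m_+=i\omega$ and $m_-=i/\omega$. Then
\[
\zeta^\top M\zeta=i\,\frac{\zeta_1^2+\zeta_2^2+i(\omega-\omega^{-1})\zeta_1\zeta_2}{\omega+\omega^{-1}},\qquad
|R_q|=\frac{\omega-\omega^{-1}}{\omega+\omega^{-1}}.
\]
The arguments fill the stated interval with $\tan\alpha=\frac12(\omega-\omega^{-1})$, and this is equivalent to $\sin\alpha=|R_q|$.
\end{proof}

\begin{lemma}\label{pos-lem}
Let $q$ be semibounded. Let $H\colon\C_+\to\C\setminus(-\infty,0]$ be analytic, with boundary argument $\pi(1-\eta)$. Then $\sqrt H\,M$ is Herglotz if and only if
\begin{equation}\label{adm}
|R_q(\la)|\le\sin\frac{\pi\eta(\la)}2\quad\text{for almost every }\la\in\R .
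\end{equation}
\end{lemma}

\begin{proof}
For $\zeta\in\R^2\setminus\{0\}$, the function
\[
g_\zeta=\tfrac12\arg H+\arg(\zeta^\top M\zeta)-\tfrac\pi2
\]
is harmonic in $\C_+$ and takes values in $(-\pi,\pi)$. The symmetric matrix $\sqrt H\,M$ is Herglotz if and only if $|g_\zeta|\le\frac\pi2$ for all $\zeta$. By Lemma \ref{angle-lem},
\[
\max_\zeta|g_\zeta(z)|=\tfrac12|\arg H(z)|+\arcsin|R_q(z)| .
\]
The right side has the boundary values $\frac\pi2|1-\eta|+\arcsin|R_q|$, and \eqref{adm} says that they are at most $\frac\pi2$. Hence \eqref{adm} is necessary. If it holds, then the boundary values of each $g_\zeta$ lie in $[-\frac\pi2,\frac\pi2]$, and (A2) gives $|g_\zeta|\le\frac\pi2$ in $\C_+$.
\end{proof}

\subsection{The correspondence}
We identify functions that agree almost everywhere.

\begin{definition}
A pair $(q,\eta)$ is \emph{admissible} if $q$ is semibounded, the function $\eta\colon\R\to[0,2]$ equals $1$ on some $(-\infty,\la_0)$ and is integrable on $(\la_0,\infty)$, and \eqref{adm} holds.
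\end{definition}

\begin{theorem}\label{main-th}
Sending a triple to its potential and its spectral shift is a bijection from the equivalence classes of minimal triples onto the admissible pairs. The inverse sends $(q,\eta)$ to the triple with Moser transform
\[
N(z)=\frac{2}{\sqrt{\la_0-z}}\exp\Big(-\frac12\int_{\la_0}^\infty\frac{\eta(\la)\,d\la}{\la-z}\Big)\,M(z).
\]
\end{theorem}

\begin{proof}
The potential of a triple is bounded. By Lemmas \ref{eta-lem}, \ref{weyl-lem}, and \ref{pos-lem}, the pair $(q,\eta)$ is admissible and $N$ is given by the stated formula. By Lemma \ref{inv-lem}, the map is injective.

Now let $(q,\eta)$ be admissible. After a shift, we may assume that $\la_0=0<\la_q$. Define $H$ by \eqref{H-eta}. Its argument is the Poisson integral of $\pi(1-\eta)$, so it lies in $(-\pi,\pi)$. Put $N=2\sqrt H\,M$, and denote the entries by $U,V,W$. Then $V^2-UW=H$. By Lemma \ref{pos-lem}, $N$ is Herglotz. It is analytic and real on $(-\infty,0)$, so its measure $\mu$ is supported in $[0,\infty)$. We claim that $N$ has the form \eqref{N-def} and that $\mu$ satisfies the conditions of Lemma \ref{inv-lem}.

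Let $z=is$ with $s\to+\infty$. We have $-zH=1+O(1/s)$, and $m_\pm=-\sqrt{-z}+o(1)$ by (A3). Therefore
\[
a:=1+zU\to0,\qquad b:=1+W\to0,\qquad c:=zV\to0 .
\]
By (A1), $U=\int d\mu_{11}/(\la-z)$ and $\mu_{11}(\R)=1$. Hence $a=\int\la\,d\mu_{11}/(\la-z)$.

The Herglotz function $b$ has no linear term, and
\[
\Re b(is)=\mathrm{const}+\int\Big(\frac{\la}{\la^2+s^2}-\frac{\la}{\la^2+1}\Big)d\mu_{22}\to0 .
\]
By monotone convergence, $\int\la(\la^2+1)^{-1}d\mu_{22}$ is finite and equals the constant. Thus $b=\int d\mu_{22}/(\la-z)$.

It follows that $a(is)$ and $b(is)$ lie in the closed first quadrant, so that $|a|,|b|\le|a+b|$ and $ab=o(|a+b|)$. The algebraic identity \eqref{abc} now gives $a+b=O(1/s)$. For $\sigma=\la\mu_{11}+\mu_{22}$ we have
\[
s\Im(a+b)(is)=\int\frac{s^2\,d\sigma}{\la^2+s^2},
\]
so $\sigma$ is finite. In particular $\mu_{12}$ is finite, and $V$ differs from $\int d\mu_{12}/(\la-z)$ by an affine function. Since $zV\to0$, this function vanishes and $\mu_{12}(\R)=0$. The claim is proved.

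By Lemma \ref{inv-lem}, $N$ is the Moser transform of a minimal triple. Its spectral shift is $\eta$, because $V^2-UW=H$. By Lemma \ref{weyl-lem}, its potential has the Weyl matrix $M$, and therefore the Weyl functions $m_\pm$. By the Borg--Marchenko theorem (A3), this potential is $q$.
\end{proof}

\begin{corollary}\label{char-cor}
Let $q\in L^1_{\mathrm{loc}}(\R)$ be real.
\begin{enumerate}
\item[(a)] The function $q$ is the potential of a triple of class $r$ if and only if \eqref{star} holds.
\item[(b)] In that case, the least energy of a triple with potential $q$ is $\la_q+\Delta_q$, where
\[
\Delta_q=\frac2\pi\int_{\la_q}^\infty\arcsin|R_q(\la)|\,d\la .
\]
Up to equivalence, exactly one minimal triple attains it. This triple is of class $r$ and satisfies $A\ge\la_q$.
\item[(c)] The function $q$ is the potential of a triple with a bounded operator $A$ if and only if $q$ is semibounded and $R_q=0$ almost everywhere on a right half-line.
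\end{enumerate}
\end{corollary}

\begin{proof}
Put $\eta_q=\frac2\pi\arcsin|R_q|$. Then $\frac2\pi|R_q|\le\eta_q\le|R_q|$, and $\eta_q=1$ below $\la_q$. This function satisfies \eqref{adm}, and every $\eta$ that satisfies \eqref{adm} is at least $\eta_q$. So (a) and (b) follow from Theorems \ref{main-th} and \ref{class-th}(a) and from \eqref{H-eta}. The inequality $A\ge\la_q$ holds because, for $\eta=\eta_q$, the matrix $N$ is analytic and real below $\la_q$.

If $A$ is bounded, then $\log\big((\la_0-z)H\big)$ is analytic at infinity and real for large real $z$. So $\eta=0$, and hence $R_q=0$, on a right half-line. Conversely, let $R_q=0$ on $(\la_1,\infty)$, and take $\eta=\eta_q$. By Lemma \ref{angle-lem}, $U$ and $W$ have boundary argument $\pi$ almost everywhere on $(\la_1,\infty)$. By (A2) and (A1), $\mu$ vanishes there.
\end{proof}

The class in (c) is that of the generalized reflectionless potentials, which go back to Marchenko \cite{Mar}.

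\begin{example}
Let $\cH$ be finite-dimensional, with any multiplicities of the eigenvalues. Then $H$ is rational, and $\eta$ is a step function with values $0,1,2$. Where $\eta\ne1$ we have $R_q=0$, and where $\eta=1$ the matrix $M$ is real and meromorphic. So $q$ is a finite-gap potential, possibly with finitely many eigenvalues, as in the classical correspondence.
\end{example}

\begin{example}
For the soliton $q=-2\operatorname{sech}^2t$ we have $\la_q=-1$ and $\Delta_q=1$. The triple in (b) is given by $A=\operatorname{diag}(-1,0)$ and $x=(\operatorname{sech}t,\tanh t)$, and its energy is indeed $0$.
\end{example}

\begin{example}\label{refl-ex}
Let $q$ be semibounded and reflectionless on its spectrum $S$, for instance periodic. Then $|R_q|$ is the indicator function of $\R\setminus S$, and $\Delta_q$ is the total length of the gaps. So $q$ comes from a Neumann system if and only if this length is finite.
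\end{example}

\section{The Mumford flows}\label{s5}

From now on $A\ge0$. A dot always denotes the derivative along \eqref{N-sys}.

\subsection{Bounded triples}
For a bounded triple we may replace $\cH$ by the range of some $P_s$, so that $A$ is bounded. For any $(x,y)\in\cH\times\cH$, formula \eqref{N-def} then defines a Lax matrix, analytic at infinity:
\[
L(z)=\begin{pmatrix}-V&U\\-W&V\end{pmatrix}=E-\sum_{j\ge0}L_jz^{-j-1},\qquad
E=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad L_j=\begin{pmatrix}-v_j&u_j\\-w_j&v_j\end{pmatrix}.
\]

\begin{definition}
For $k\ge0$, the \emph{$k$-th Mumford flow}, with time $t_k$ and $\partial_k=\partial/\partial t_k$, is
\[
\partial_k\binom xy=K_k(A)\binom xy,\qquad K_k(z)=\big[-z^{k+1}L(z)\big]_++u_{k+1}E,
\]
where $[\,\cdot\,]_+$ denotes the polynomial part.
\end{definition}

On $\cM^0$, the flow with $k=0$ is \eqref{N-sys}, so that $t_0=t$. The first row of $K_k$ is $(-\frac12\dot B_k,\,B_k)$, where $B_k=\sum_{j=0}^ku_jz^{k-j}$.

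\begin{lemma}\label{bounded-lem}
For bounded $A$, these flows preserve $\cM^0$, are complete on it, and commute. They satisfy
\begin{equation}\label{lax}
\partial_kL=[K_k,L],\qquad \partial_kH=0,\qquad \partial_kq=2\dot u_{k+1}.
\end{equation}
\end{lemma}

\begin{proof}
Write $L=E+\int d\Lambda(\la)/(\la-z)$. Since $K_k$ is traceless, the flow gives $\partial_k\Lambda=[K_k(\la),\Lambda]$. Hence $\partial_kL-[K_k,L]$ is a polynomial in $z$. Put
\[
Q_k=K_k+z^{k+1}L=u_{k+1}E-L_{k+1}z^{-1}+O(z^{-2}).
\]
Then
\[
[K_k,L]=[Q_k,L]=z^{-1}[E,\,L_{k+1}-u_{k+1}L_0]+O(z^{-2}).
\]
So the polynomial vanishes at infinity, and the Lax equation holds. Its coefficient of $z^{-1}$ reads
\[
\partial_ku_0=0,\qquad \partial_kv_0=u_{k+1}(u_0-1),\qquad \partial_kw_0=2u_{k+1}v_0-2v_{k+1}.
\]
Thus $\cM^0$ is invariant. The function $H=-\det L$ is conserved, and so is $h_0$. The orbits of our polynomial vector fields are therefore bounded, hence complete. Since $q=h_0-2w_0$, we get $\partial_kq=4v_{k+1}=2\dot u_{k+1}$.

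By the Lax equations, the polynomial $Z=\partial_lK_k-\partial_kK_l+[K_k,K_l]$ equals
\[
\partial_lQ_k-\partial_kQ_l+[Q_k,Q_l]=(\partial_lu_{k+1}-\partial_ku_{l+1})E+O(z^{-1}).
\]
From $\partial_lU=2B_lV-\dot B_lU$ we find
\[
\partial_lu_{k+1}=2\sum_{j=0}^{l}(u_jv_{k+l+1-j}-v_ju_{k+l+1-j}).
\]
If $k<l$, the terms with $k<j\le l$ cancel under $j\mapsto k+l+1-j$. So $\partial_lu_{k+1}=\partial_ku_{l+1}$ and $Z=0$, which means that the flows commute.
\end{proof}

Fix $r\ge0$, and let $\bt=(t_0,\dots,t_{r+1})$. Since $Z=0$, the equations $\partial_kT=K_kT$ have a common solution $T(z;\bt)$ with $T(z;0)=I$. It is entire in $z$, is real for real $z$, and has determinant $1$. Writing $p=(x,y)^\top$, we have
\begin{equation}\label{T-act}
p(\bt)=T(A;\bt)p,\qquad \mu(\bt)=T\mu T^\top,\qquad L(\bt)=TLT^{-1}.
\end{equation}

\subsection{Estimates for the transfer matrix}
For $k\ge1$ and unbounded $A$, the Mumford vector fields lose derivatives. We shall therefore pass to the limit in $T$ and not in the equations of motion. In the next two lemmas the triple is bounded, but the constants depend on it only through an upper bound for $\Sigma_r$. By \eqref{lax} and \eqref{tails}, such a bound holds on the whole orbit. In particular, $q$ and $u_1,\dots,u_{r+1}$ are uniformly bounded.

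\begin{lemma}\label{growth-lem}
For all $z\in\C$ we have $\|T(z;\bt)\|\le\exp\big(C(1+|\bt|)(1+|z|)^{r+2}\big)$.
\end{lemma}

\begin{proof}
The matrix $T(z;\bt)$ is a product of $r+2$ matrices, in each of which only one time varies. The factor for $t_0$ is estimated directly from \eqref{transfer}. Let $1\le k\le r+1$. We vary only $t=t_0$ and $\tau=t_k$, and let $\Psi=(\psi,\dot\psi)^\top$ be a column of $T$. Then
\[
\ddot\psi=(q-z)\psi,\qquad \partial_\tau\psi=B_k\dot\psi-\tfrac12\dot B_k\psi .
\]
With $\beta=1+|z|+\sup|q|$, the first equation gives
\begin{equation}\label{two-sided}
e^{-\beta|t|}\,|\Psi(0,\tau)|\le|\Psi(t,\tau)|\le e^{\beta|t|}\,|\Psi(0,\tau)| .
\end{equation}
Put $\varphi=e^{-3\beta|t|}$, $J(\tau)=\int\varphi|\psi|^2dt$, and $J_1(\tau)=\int\varphi|\dot\psi|^2dt$. Integration by parts gives $J_1\le3\beta\sqrt{JJ_1}+\beta J$, so $J_1\le11\beta^2J$. A second integration by parts removes the derivative from $B_k$:
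\[
|J'|=\Big|\Re\int B_k\Big(2\varphi\bar\psi\dot\psi+\frac{d}{dt}\big(\varphi|\psi|^2\big)\Big)dt\Big|\le C\beta^{k+1}J .
\]
These operations are justified by \eqref{two-sided}, since $B_k$ and $\dot B_k$ are bounded for a bounded triple. Again by \eqref{two-sided}, $J(0)\le2/\beta$ and $J+J_1\ge2|\Psi(0,\tau)|^2/(5\beta)$. Gronwall's inequality now yields $|\Psi(0,\tau)|^2\le60\beta^2\exp(C\beta^{k+1}|\tau|)$.
\end{proof}

For $0\le k\le r+1$, define the \emph{phases}
\begin{equation}\label{phase}
\Theta_k(z)=-\frac12z^{k+1}\sqrt{H(z)}\,\Big(3+zH(z)+\sum_{j=0}^{k-1}h_jz^{-j-1}\Big).
\end{equation}
They depend only on $H$, and they are defined for every triple of class $r$.

\begin{lemma}\label{phase-lem}
Let $\Theta=\sum_kt_k\Theta_k$. On every non-real ray, for large $|z|$ and locally uniformly in $\bt$,
\begin{equation}\label{BA}
T(z;\bt)\,\xi_\pm=e^{\mp\Theta}\big(1+O(|z|^{-1/2})\big)\binom{1}{\mp\sqrt{-z}+O(|z|^{-1/2})}.
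\end{equation}
\end{lemma}

\begin{proof}
By \eqref{N=M}, $L\xi_\pm=\mp\sqrt H\,\xi_\pm$. By \eqref{T-act}, therefore, $T\xi_\pm=e_\pm\xi_\pm(\bt)$ with nonzero scalars $e_\pm$. In view of \eqref{basic}, it is enough to estimate $e_\pm$. The first row of $K_k$ gives
\[
\partial_k\log e_\pm=-\tfrac12\dot B_k+B_k\frac{V\mp\sqrt H}{U}=\tfrac12\partial_k\log U\mp\frac{\sqrt H\,B_k}{U}.
\]
Hence $e_\pm=(U(\bt)/U(0))^{1/2}e^{\mp\chi}$, where $\chi(0)=0$ and $\partial_k\chi=\sqrt H\,B_k/U$. The first factor is $1+O(|z|^{-1})$. We must show that $\chi=\Theta+O(|z|^{-1/2})$, and we may treat the times one after another. By \eqref{basic},
\begin{equation}\label{chi0}
\partial_0\chi=\Theta_0+O(|z|^{-1/2}),\qquad \Theta_0=-z\sqrt H+O(|z|^{-1/2}).
\end{equation}

Let $1\le k\le r+1$, and put $\rho_j=\int\la^{j+1}d\mu_{11}/(\la-z)$. Since $u_k$ is bounded, $\rho_k=O(1)$ and $\rho_{k-1}=O(|z|^{-1})$. We have $B_k=-z^{k+1}U+\rho_k$, so
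\begin{equation}\label{BU}
B_k/U=-z^{k+1}-z\rho_k+O(1).
\end{equation}
By \eqref{mu-eq}, $\frac12\ddot\mu_{11}=\sigma-2\la\mu_{11}+q\mu_{11}$. Integrating this against $\la^k/(\la-z)$, we obtain
\[
2\rho_k=\varepsilon_{k-1}+q\rho_{k-1}-\tfrac12\ddot\rho_{k-1}.
\]
Fix $\varphi\in C_c^\infty(\R)$ with $\int\varphi\,dt=1$. Multiply by $\varphi(t)$, integrate by parts twice, and apply \eqref{H-exp} with $k-1$ in place of $r$. The result is
\[
2\int\varphi\,\rho_k\,dt=z^k\Big(1+zH+\sum_{j=0}^{k-1}h_jz^{-j-1}\Big)+O(|z|^{-1}).
\]
Together with \eqref{BU}, this gives $\int\varphi\,\partial_k\chi\,dt=\Theta_k+O(|z|^{-1/2})$. Regard $\chi$ as a function of $t=t_0$ and $\tau=t_k$. By \eqref{chi0},
\[
\chi(0,\tau)-\chi(0,0)=\int\varphi(t)\big(\chi(t,\tau)-\chi(t,0)\big)dt+O(|z|^{-1/2})=\tau\Theta_k+O(|z|^{-1/2}).\qedhere
\]
\end{proof}

Like a Baker--Akhiezer function, the matrix $T$ is determined by its asymptotics.

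\begin{lemma}\label{rigid-lem}
For given functions $\xi_\pm$ and $\Theta$, there is at most one entire $SL_2(\C)$-valued function of finite order that satisfies \eqref{BA} on every non-real ray.
\end{lemma}

\begin{proof}
Let $T$ and $T'$ be two such functions. Then $X=T'T^{-1}$ is entire and of finite order. On every non-real ray,
\[
X\binom1{\ell_\pm}=c_\pm\binom1{\ell'_\pm},\qquad c_\pm\to1,\qquad \ell_\pm,\ \ell_\pm'=\mp\sqrt{-z}+o(1).
\]
Thus $X_{12}=(c_+-c_-)/(\ell_+-\ell_-)\to0$, and $X_{12}=0$ by (A4). Next, $X_{11}=c_+\to1$, so $X_{11}=X_{22}=1$. Finally, $X_{21}=\ell'_+-\ell_+\to0$, so $X=I$.
\end{proof}

\subsection{Extension to the whole phase space}
Let $\mu_n$ and $\mu$ be measures of triples of class $r$, possibly with different operators. We say that $\mu_n\to\mu$ \emph{in class $r$} if the integrals of compactly supported continuous functions converge and
\[
\lim_{s\to\infty}\ \sup_n\int_{(s,\infty)}\la^r\,d\sigma^{(n)}=0 .
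\]
In that case the moments of weight at most $2r+2$ converge, and hence so do $h_0,\dots,h_r$. The functions $N$, $H$, $\xi_\pm$, and $\Theta_0,\dots,\Theta_{r+1}$ converge pointwise on $\C\setminus\R$.

\begin{lemma}\label{limit-lem}
Let $\mu_n$ be measures of bounded triples. Suppose that $\mu_n\to\mu$ in class $r$ and that $\bt_n\to\bt$. Then $T_n(z;\bt_n)$ converges, locally uniformly in $z$, to a matrix $T(z;\bt)$ that depends only on $\mu$ and $\bt$. Moreover, $\mu_n(\bt_n)\to T\mu T^\top$ in class $r$.
\end{lemma}

\begin{proof}
By Lemma \ref{growth-lem} and Montel's theorem, every subsequence of $T_n(\,\cdot\,;\bt_n)$ has a limit point. Each limit point is entire, has finite order, and has determinant $1$. The constants in Lemma \ref{phase-lem} do not depend on $n$. So each limit point satisfies \eqref{BA} with the functions $\xi_\pm$ and $\Theta$ that belong to $\mu$ and $\bt$. By Lemma \ref{rigid-lem}, it is determined by these data. The last claim follows from \eqref{T-act} and \eqref{tails}.
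\end{proof}

\begin{theorem}\label{flow-th}
The Mumford flows with $0\le k\le r+1$ extend uniquely from bounded triples to a continuous action of $\R^{r+2}$ on $\cM^r$. The time $t_0$ acts by the Neumann flow, and \eqref{T-act} holds. The action preserves $\eta$ and $|R_q|$, and its orbits are bounded in $\cM^r$.
\end{theorem}

\begin{proof}
Bounded states are dense in $\cM^r$: take $x_s=P_sx/\|P_sx\|$ and $y_s=P_sy-\ip{y}{x_s}x_s$. Let bounded states $p_n$ converge to $p$ in $\cM^r$, and let $\bt_n\to\bt$. Then $\mu_n\to\mu$ in class $r$. By Lemma \ref{limit-lem}, for each $s$,
\[
P_s\,p_n(\bt_n)=T_n(A;\bt_n)P_s\,p_n\to T(A;\bt)P_s\,p .
\]
By the same lemma, $(1-P_s)p_n(\bt_n)\to0$ in $\cH^{r+1}\times\cH^r$ as $s\to\infty$, uniformly in $n$. So $p_n(\bt_n)$ converges in $\cM^r$, and the limit depends only on $p$ and $\bt$. This gives the continuous extension.

The group law, the identification of the $t_0$-flow, the identities \eqref{T-act}, and the conservation of $H$ pass to the limit. The orbits are bounded by \eqref{tails}. Finally, $T\xi_\pm$ is proportional to $\xi_\pm(\bt)$, and $T\in SL_2(\R)$ on the real axis. By \eqref{dets}, $|R_q|$ is conserved.
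\end{proof}

The number of flows in this theorem cannot be increased.

\begin{theorem}\label{sharp-th}
Let $A$ be unbounded, and let $k=r+2$. The time-one map of the $k$-th Mumford flow on bounded states is discontinuous in the topology of $\cM^r$.
\end{theorem}

\begin{proof}
Fix a bounded state $p=(x,y)$ with $y\ne0$. Choose $\delta>0$ such that the Neumann flow at time $\delta/2$ does not fix $p$. Choose vectors $g_n$ in the spectral subspaces of intervals $[\la_n,\la_n+1]$, where $\la_n\to\infty$, such that $\ip{A^{r+1}g_n}{g_n}=\delta$.

For large $n$, the pairs $p_n=(x,y+g_n)$ are bounded states. They converge to $p$ in $\cM^r$ and stay bounded in $\cM^{r+1}$. The function $H$ and the integrals $h_0,\dots,h_r$ of $p_n$ converge to those of $p$, whereas $h_{r+1}(p_n)\to h_{r+1}(p)+\delta$. By \eqref{phase} and \eqref{chi0}, the $k$-th phases of $p_n$ converge to
\[
\Theta_k-\tfrac\delta2z\sqrt H=\Theta_k+\tfrac\delta2\Theta_0+O(|z|^{-1/2}).
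\]
Apply Lemmas \ref{growth-lem} and \ref{phase-lem} with $r+1$ in place of $r$, and then Lemma \ref{rigid-lem}. They show that the transfer matrices of $p_n$ at $t_k=1$ converge to the transfer matrix of $p$ at $(t_0,t_k)=(\delta/2,1)$. Hence, on the range of every $P_s$, the images of $p_n$ converge to the image of $p$ at the times $(\delta/2,1)$. Since the flows commute and are invertible, this differs from the image of $p$ at the times $(0,1)$.
\end{proof}

\section{Application to the Korteweg--de Vries hierarchy}\label{s6}

\subsection{Global solutions}
Put
\[
\mathcal Q(G)=\tfrac14\dot G^2-\tfrac12G\ddot G+(q-z)G^2 .
\]
The equation $\mathcal Q(G)=-z$ has a unique formal solution $G=1+\sum_{j\ge1}G_jz^{-j}$. Its coefficients are the Gelfand--Dickey polynomials $G_1=\frac12q$, $G_2=\frac38q^2-\frac18\ddot q$, and so on. If $q^{(i)}$ is given the weight $i+2$, then $G_j$ is homogeneous of weight $2j$.

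\begin{definition}
The \emph{$k$-th KdV equation} is $\partial q/\partial\tau_k=2\dot G_{k+1}$, where $\tau_0=t$ is the spatial variable. For $k=1$ it is the KdV equation $4\,\partial q/\partial\tau_1=6q\dot q-q^{(3)}$.
\end{definition}

By homogeneity, $G_{k+1}$ is a multiple of $q^{(2k)}$ plus a polynomial in $q,\dots,q^{(2k-2)}$. So the $k$-th equation has a meaning in distributions when these $2k-1$ functions are continuous.

For a triple of class $r$, define $\gamma_0=1,\gamma_1,\dots,\gamma_{r+1}$ by
\[
\Big(1+\sum_{j=0}^rh_jz^{-j-1}\Big)^{-1/2}=\sum_{j=0}^{r+1}\gamma_jz^{-j}+O(z^{-r-2}).
\]

\begin{theorem}\label{kdv-th}
Let $(x,y)\in\cM^r$. Evaluate $q=\ip{Ax}{x}-\|y\|^2$ along the orbit of Theorem \ref{flow-th} at the times $t_j=\sum_{k=j}^{r+1}\gamma_{k-j}\tau_k$. The function $q(\tau_0,\dots,\tau_{r+1})$ and its first $2r$ spatial derivatives are bounded and continuous on $\R^{r+2}$. It solves the $k$-th KdV equation in distributions for $k\le r+1$, and classically for $k\le r-1$.
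\end{theorem}

\begin{proof}
Boundedness and continuity follow from Corollary \ref{orbit-cor} and Theorem \ref{flow-th}.

Suppose first that the triple is bounded. By \eqref{NM}, $\mathcal Q(U)=H$. Hence $G=(-zH)^{-1/2}\sum_ju_jz^{-j}$. Since $u_0$ is constant, \eqref{lax} gives
\[
2\dot G_{k+1}=2\sum_{j=0}^k\gamma_{k-j}\dot u_{j+1}=\sum_{j=0}^k\gamma_{k-j}\partial_jq=\frac{\partial q}{\partial\tau_k}.
\]
In general, approximate $(x,y)$ in $\cM^r$ by bounded states. The numbers $\gamma_j$ converge. By Theorem \ref{flow-th} and Corollary \ref{orbit-cor}, the functions $q,\dots,q^{(2r)}$ converge locally uniformly. For $k\le r+1$ we have $2k-2\le2r$, so the equation passes to the limit. For $k\le r-1$ its right side is continuous.
\end{proof}

\begin{remark}
If $\cH$ is finite-dimensional, the characteristic equation of $A$ gives a linear relation among the $u_j$ with constant coefficients. This is the stationary KdV equation of \cite{Bar}.
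\end{remark}

\begin{corollary}\label{kdv-cor}
Let $q_0$ satisfy \eqref{star}. Then the first $r+1$ KdV equations have a joint solution on $\R^{r+2}$ with $q(t,0,\dots,0)=q_0(t)$ and with the regularity stated in Theorem \ref{kdv-th}. It preserves $|R_q|$, and
\[
|q(\tau_0,\dots,\tau_{r+1})-\la_{q_0}|\le\frac2\pi\int_{\la_{q_0}}^\infty\arcsin|R_{q_0}(\la)|\,d\la .
\]
In particular, KdV has a unique global bounded solution for every semibounded potential that is reflectionless on its spectrum and has gaps of finite total length.
\end{corollary}

\begin{proof}
For a constant $a$ we have $G[q+a](z)=(1-a/z)^{-1/2}G[q](z-a)$. Adding a constant to $q$ thus amounts to a triangular linear change of the times, and we may assume that $\la_{q_0}=0$. Apply Theorems \ref{flow-th} and \ref{kdv-th} to the triple of Corollary \ref{char-cor}(b). For this triple $A\ge0$, so $|q|\le h_0=\Delta_{q_0}$ on the whole orbit.

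The last statement is the case $r=0$ of Example \ref{refl-ex}. Uniqueness is due to \cite[Theorem 1.2]{CKV}: two bounded, weak-$*$ continuous distributional solutions of KdV that agree at one time agree at all times.
\end{proof}

\subsection{Approximation by hyperelliptic Kleinian functions}
Let $A$ be as in Example \ref{fin-ex}, with distinct $a_j$. Suppose that the polynomial $-f^2H$, of degree $2n+1$, has simple roots. Then $q$ is a finite-gap solution on a nonsingular hyperelliptic curve. Up to an additive constant, it is the Kleinian function $2\wp_{1,1}$ evaluated at an affine function of the times \cite{Mum,BEL,Buc,Bar}. We call such solutions \emph{Kleinian}.

\begin{theorem}\label{klein-th}
Every solution in Theorem \ref{kdv-th} or Corollary \ref{kdv-cor} is a limit of Kleinian solutions, locally uniformly on $\R^{r+2}$ together with its first $2r$ spatial derivatives.
\end{theorem}

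\begin{proof}
For $0\le j<l^2$, move the mass of $\mu$ on $[j/l,(j+1)/l)$ to the point $j/l$, and move its mass on $[l,\infty)$ to the point $l$. The total mass is unchanged, and mass moves only to the left. We thus obtain finitely supported measures of triples that converge to $\mu$ in class $r$ as $l\to\infty$.

Split each atom of rank two into two nearby atoms of rank one. By Lemma \ref{inv-lem}, the new measure belongs to a matrix with distinct eigenvalues $a_1,\dots,a_{n+1}$. Adding an unused coordinate if necessary, we may assume that $n\ge1$.

The discriminant of $-f^2H$ is an analytic function on the connected manifold $\cM^0$ of this matrix. It does not vanish when $y=0$ and all $x_j\ne0$. Indeed, in that case $H=U$, and the roots are the $a_j$ together with $n$ points that interlace them. So an arbitrarily small change of $(x,y)$ makes the solution Kleinian.

If all these changes are small enough for each $l$, the convergence in class $r$ is preserved. Lemma \ref{limit-lem} and Corollary \ref{orbit-cor} then give the claim.
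\end{proof}

\appendix

\section{Herglotz and Weyl functions}\label{sA}

\noindent\textbf{(A1)} (See \cite{GT,Tes}.) A scalar or symmetric matrix Herglotz function has the form
\[
F(z)=C_0+C_1z+\int\Big(\frac1{\la-z}-\frac{\la}{1+\la^2}\Big)d\nu(\la),
\]
where $C_0$ is real, $C_1\ge0$, $\nu\ge0$, and $\int(1+\la^2)^{-1}d\nu<\infty$. The measure $\nu$ is the vague limit of $\pi^{-1}\Im F(\la+i\epsilon)\,d\la$ as $\epsilon\downarrow0$. A scalar $F$ equals $\int d\nu/(\la-z)$ with finite $\nu$ if and only if $F(is)=O(1/s)$, and then $-isF(is)\to\nu(\R)$. A nonzero scalar $F$ has finite nonzero boundary values almost everywhere.

\medskip
\noindent\textbf{(A2)} A bounded harmonic function on $\C_+$ is the Poisson integral of its boundary values. Consequently, a nonzero Herglotz function whose boundary argument is $\pi$ almost everywhere on an open interval continues analytically across that interval, with real values.

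\medskip
\noindent\textbf{(A3)} For a semibounded $q$, the operator $-\partial^2+q$ is in the limit point case at $\pm\infty$ \cite{Har}. Let $\psi_\pm$ be the solutions of $-\ddot\psi+q\psi=z\psi$ that are square integrable near $\pm\infty$, and put $m_\pm=\pm\dot\psi_\pm(0)/\psi_\pm(0)$. Then $\Im m_\pm>0$ on $\C_+$, and $m_\pm$ and $M$ are analytic and real on $(-\infty,\la_q)$ \cite{Tes}. On non-real rays, $m_\pm=-\sqrt{-z}+o(1)$ \cite{Atk}. By the Borg--Marchenko theorem, $m_\pm$ determines $q$ almost everywhere on the corresponding half-line \cite{Ben}.

\medskip
\noindent\textbf{(A4)} An entire function of finite order that is bounded on each non-real ray is constant. This is the Phragm\'en--Lindel\"of theorem, applied to finitely many narrow sectors with non-real sides, followed by Liouville's theorem.

\begin{thebibliography}{99}

\bibitem{Atk} F.~V. Atkinson, \emph{On the location of the Weyl circles}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{88} (1981), 345--356.

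\bibitem{BHMP} D. Bambusi, E. Haus, S. Marrocco, M. Procesi, \emph{On the integrability of the Kirchhoff--Pohozaev equation on tori and the classification of its solutions}, arXiv:2609.01891.

\bibitem{Bar} P. Baron, \emph{The Neumann--Moser dynamical system and the Korteweg--de Vries hierarchy}, arXiv preprint, February 2024.

\bibitem{Ben} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. \textbf{218} (2001), 131--132.

\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein, M. Luki\'c, \emph{Almost periodicity in time of solutions of the KdV equation}, arXiv:1509.07373.

\bibitem{Buc} V.~M. Buchstaber, \emph{The Mumford dynamical system and hyperelliptic Kleinian functions}, arXiv:2402.09218.

\bibitem{BEL} V.~M. Buchstaber, V.~Z. Enolski, D.~V. Leykin, \emph{Hyperelliptic Kleinian functions and applications}, arXiv:solv-int/9603005.

\bibitem{CaKV} L. Campos, R. Killip, M. Vi\c san, \emph{Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation}, arXiv:2608.25047.

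\bibitem{CKV} A. Chapouto, R. Killip, M. Vi\c san, \emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity}, Duke Math. J. \textbf{173} (2024); arXiv:2209.07501.

\bibitem{DLT} P. Deift, F. Lund, E. Trubowitz, \emph{Nonlinear wave equations and constrained harmonic motion}, Comm. Math. Phys. \textbf{74} (1980), 141--188.

\bibitem{Dev} R.~L. Devaney, \emph{Transversal homoclinic orbits in an integrable system}, Amer. J. Math. \textbf{100} (1978), 631--642.

\bibitem{DH} H.~R. Dullin, H. Han{\ss}mann, \emph{The degenerate C. Neumann system I: symmetry reduction and convexity}, arXiv:1205.1834.

\bibitem{EVY} B. Eichinger, T. VandenBoom, P. Yuditskii, \emph{KdV hierarchy via Abelian coverings and operator identities}, arXiv:1802.00052.

\bibitem{FNR} H. Flaschka, A.~C. Newell, T. Ratiu, \emph{Kac--Moody Lie algebras and soliton equations II}, Physica D \textbf{9} (1983), 300--323.

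\bibitem{GS} F. Gesztesy, B. Simon, \emph{The xi function}, Acta Math. \textbf{176} (1996), 49--71.

\bibitem{GT} F. Gesztesy, E. Tsekanovskii, \emph{On matrix-valued Herglotz functions}, Math. Nachr. \textbf{218} (2000), 61--138.

\bibitem{GWP} \emph{Global well-posedness of the Korteweg--de Vries equation with smooth non-decaying initial data}, arXiv:2612.41665.

\bibitem{Har} P. Hartman, \emph{Differential equations with non-oscillatory eigenfunctions}, Duke Math. J. \textbf{15} (1948), 697--709.

\bibitem{KV} R. Killip, M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. \textbf{190} (2019), 249--305.

\bibitem{KKZ} X. Kong, S. Kotani, S. Zhang, \emph{Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra}, arXiv:2611.29422.

\bibitem{Kot} S. Kotani, \emph{Construction of KdV flow: a unified approach}, arXiv:2107.05428.

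\bibitem{KL} S. Kotani, J. Li, \emph{Uniform estimate of potentials by reflection coefficients and its application to KdV flow}, J. Math. Phys. Anal. Geom. \textbf{19} (2023), 150--171.

\bibitem{LY} M. Luki\'c, G. Young, \emph{Uniqueness of solutions of the KdV-hierarchy via Dubrovin-type flows}, arXiv:1910.10237.

\bibitem{Mar} V.~A. Marchenko, \emph{The Cauchy problem for the KdV equation with non-decreasing initial data}, in: What is Integrability?, Springer, 1991, 273--318.

\bibitem{MT} H.~P. McKean, E. Trubowitz, \emph{Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points}, Comm. Pure Appl. Math. \textbf{29} (1976), 143--226.

\bibitem{Mos} J. Moser, \emph{Various aspects of integrable Hamiltonian systems}, in: Dynamical Systems, Progr. Math. \textbf{8}, Birkh\"auser, 1980, 233--289.

\bibitem{Mum} D. Mumford, \emph{Tata Lectures on Theta II}, Progr. Math. \textbf{43}, Birkh\"auser, 1984.

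\bibitem{Neu} C. Neumann, \emph{De problemate quodam mechanico, quod ad primam integralium ultraellipticorum classem revocatur}, J. Reine Angew. Math. \textbf{56} (1859), 46--63.

\bibitem{Tes} G. Teschl, \emph{Mathematical Methods in Quantum Mechanics}, 2nd ed., Amer. Math. Soc., 2014.

\bibitem{Uhl} K. Uhlenbeck, \emph{Equivariant harmonic maps into spheres}, in: Harmonic Maps, Lecture Notes in Math. \textbf{949}, Springer, 1982, 146--158.

\bibitem{Ves} A.~P. Veselov, \emph{Finite-zone potentials and integrable systems on a sphere with quadratic potential}, Funct. Anal. Appl. \textbf{14} (1980), 37--39.

\end{thebibliography}

\end{document}
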